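\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\im}{im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{Weak and Strong Extremal Forms of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the extreme rays of the cone of nonnegative forms of degree $2d$ in $n$ variables. Let $N$ be the dimension of this cone and $\delta=\lceil (N-1)/n\rceil$. For every $n\ge3$ and all large $d$, we prove that the extremal forms make up a set of dimension exactly $N-\delta$, and that a general one has exactly $\delta$ real zeros, all nondegenerate. We also determine the dimension of the set of weak extremals, which is strictly larger. The construction gives a nonnegative version of the Alexander--Hirschowitz theorem: for each $r\le (N-1)/n$, an open set of $r$-point configurations occurs as zero sets of nonnegative forms. The main technical step shows that every hypersurface of large degree which is singular at nearly the maximal number of general points has ordinary double points at most of them.
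\end{abstract}

\section{Introduction}

Hilbert \cite{Hil} showed in 1888 that nonnegative forms need not be sums of squares. Since then, their extreme rays have been the natural place to look for the difference between the two notions, a point of view developed by Choi--Lam \cite{CL} and Reznick \cite{Rez}. The same objects appear in the Calculus of Variations, where nonnegative forms are the symbols of quasiconvex quadratic integrands. Milton \cite{Mil} singled out the integrands from which no square can be subtracted as the ones to use in bounds for composite materials, and Harutyunyan--Milton \cite{HM} asked for their classification in the $3\times3$ case.

We follow the terminology of Blekherman, Rai\c{t}\u{a}, Shankar and Sinn \cite{BRSS}. Let $P=P_{n,2d}$ be the cone of nonnegative forms of degree $2d$ in $n$ real variables. A nonzero $F\in P$ is a \emph{strong extremal} if it spans an extreme ray of $P$. It is a \emph{weak extremal} if $F\ge q^2$ holds only for $q=0$. It is proved in \cite{BRSS} that weak extremal $3\times3$ biquadratics are strong. The proof rests on a description of the extremal ternary sextics that extends work of Kunert--Scheiderer \cite{KS}. Earlier, Blekherman, Hauenstein, Ottem, Ranestad and Sturmfels \cite{BHORS} had found the Zariski closures of the non-square extreme rays of $P_{3,6}$ and $P_{4,4}$. For nonnegative forms on curves, see \cite{BBS}.

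These results leave the general problem open:
\begin{quote}
How many extremals does $P_{n,2d}$ have, and what does a typical one look like?
\end{quote}
To our knowledge, not even the dimension of the set of extreme rays was known beyond Hilbert's cases and the two cones just mentioned. We solve the problem for any number of variables and all large degrees.

Write $N_e=\binom{e+n-1}{n-1}$ for the dimension of the space of forms of degree $e$, and put
\[
N=N_{2d},\qquad \delta=\left\lceil\frac{N-1}{n}\right\rceil .
\]
Zeros are taken in $\R\PP^{n-1}$. A zero of a nonnegative form is \emph{round} if the Hessian in an affine chart is positive definite. Dimensions refer to semialgebraic subsets of the $N$-dimensional space of forms.

\begin{theorem}\label{thm:strong}
Let $n\ge3$ and let $d$ be sufficiently large in terms of $n$. The set of strong extremals of $P_{n,2d}$ has dimension $N-\delta$. Outside a subset of smaller dimension, every strong extremal has exactly $\delta$ zeros, all of them round, and spans an exposed ray.
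\end{theorem}

The numbers have a simple meaning. A round zero imposes $n$ linear conditions on a form, but costs only one parameter if it is allowed to move. This count is wrong for ternary sextics: it predicts nine zeros and dimension $19$, whereas the true values are ten and $18$ \cite{BHORS}. We show in Section~\ref{sec:cons} that for $n=3$ the theorem holds for every $d\ge4$.

The extremals are obtained by adding one zero at a time, while keeping the zeros in general position for as long as this is numerically possible.

\begin{theorem}\label{thm:zeros}
Let $n\ge3$, let $d$ be sufficiently large, and let $0\le r\le (N-1)/n$. There is a nonempty open set $\Omega_r\subset(\R\PP^{n-1})^r$ such that every $\Gamma\in\Omega_r$ is the zero set of a form in $P_{n,2d}$ with round zeros. The face of $P_{n,2d}$ of forms vanishing on $\Gamma$ has dimension $N-rn$.
\end{theorem}

The range of $r$ is optimal, since by the Alexander--Hirschowitz theorem \cite{AH} no nonzero form is singular at more general points. Previous constructions of faces with general zeros perturb a sum of squares, as Hilbert did, and reach $N_d-n$ points \cite{Rez,BIK}. Our range is larger by a factor tending to $2^{n-1}/n$. In the additional range the faces contain no squares once $r\ge N_d$. This settles the comparison of weak and strong extremals in large degree.

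\begin{theorem}\label{thm:weak}
Let $n\ge3$ and let $d$ be sufficiently large. The set of weak extremals of $P_{n,2d}$ has dimension $N-N_d$, which exceeds $N-\delta$. In particular, a general weak extremal is not strong.
\end{theorem}

The upper bounds on the dimensions hold for all $n$ and $d$ and are proved in Section~\ref{sec:upper}. The construction occupies Section~\ref{sec:construction}. It relies on a result about complex hypersurfaces, which we prove in Section~\ref{sec:key}. We do not compute the threshold for $d$ when $n\ge4$, and we do not treat fixed degree with many variables. In particular, the corresponding problem for biquadratics of large format remains open here.

Several ideas have precedents. Adding zeros until a form becomes rigid was used numerically for entanglement witnesses in \cite{HHMS}. Differentiating a family of hypersurfaces with moving singular points goes back to Terracini, and positive-dimensional singular loci through general points are the contact loci of Chiantini--Ciliberto \cite{CC}. The stabilization argument in Section~\ref{sec:high} is of a kind familiar for secant varieties; see \cite{BC}. For nodal plane curves, the complex counterpart of Theorem~\ref{thm:strong} is due to Treger \cite{Tre}.

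\section{Quasiconvexity and nonnegative forms}\label{sec:prel}

Let $\Phi$ be a quadratic form on symmetric $d$-tensors on $\R^n$, and put $F(\xi)=\Phi(\xi^{\otimes d})$. By Plancherel's theorem, $\int\Phi(\nabla^d\varphi)\ge0$ for all scalar test functions $\varphi$ if and only if $F\ge0$. Thus $P_{n,2d}$ is the cone of quasiconvex quadratic integrands of order $d$ modulo null Lagrangians, and our theorems describe its extremals. From now on we work only with forms.

Put $D=n-1$ and let $R_e$ be the space of forms of degree $e$. In an affine chart, we regard forms as polynomials in $D$ variables. The \emph{corank} of a singular point is the corank of the $D\times D$ Hessian there. We write $mp$ for the scheme defined by the $m$-th power of the maximal ideal of a point $p$. For a tuple $\Gamma$ of distinct points, $W_\Gamma$ is the space of forms of the degree under discussion that are singular at all points of $\Gamma$. The notation $a\lesssim b$ means $|a|\le Cb$ for some constant $C$. We use standard facts on semialgebraic sets and Nash manifolds from \cite{BCR}.

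For $F\in P$ put
\[
I(F)=\{G\in R_{2d}: G\lesssim F\}.
\]
Then $G\in I(F)$ if and only if $F\pm\varepsilon G\ge0$ for small $\varepsilon$. Hence a nonzero $F$ is a strong extremal exactly when $I(F)=\R F$.

If all zeros of $F$ are round, they form a finite set $\Gamma$, and $I(F)=W_\Gamma$. In that case $F$ is a relative interior point of the face $P(\Gamma)=P\cap W_\Gamma$, which spans $W_\Gamma$ and is exposed by a sum of point evaluations.

Near a zero of corank $c$, the splitting lemma gives analytic coordinates in which $F\in P$ becomes
\begin{equation}\label{eq:split}
f=\varphi(x')+|x''|^2,\qquad x'\in\R^c,\quad x''\in\R^{D-c}.
\end{equation}
Here $\varphi\ge0$ vanishes to order at least three, and therefore to order at least four.

A finite scheme $Z$ is \emph{independent in degree $e$} if the restriction from $R_e$ to $Z$ is surjective. We use the following part of the Alexander--Hirschowitz theorem.

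\begin{theorem}[\cite{AH}]\label{thm:AH}
If $e\ge5$ and $rn\le N_e$, then a union of $r$ general double points is independent in degree $e$.
\end{theorem}

\begin{lemma}\label{lem:add}
Let $Z$ be independent in degree $e-4$. Let $Z'$ be disjoint from $Z$ and either contained in some $4q$ or equal to two reduced points. Then $Z\cup Z'$ is independent in degree $e$.
\end{lemma}
\begin{proof}
The ideal of $Z$ is $(e-3)$-regular, so it is generated in degrees at most $e-3$. Hence some form of degree $e-3$ vanishes on $Z$ and at no point of $Z'$. Its products with cubics surject onto $Z'$. Since $Z$ is also independent in degree $e$, the claim follows.
\end{proof}

\section{Upper bounds for families of extremals}\label{sec:upper}

In this section $n$ and $d$ are arbitrary. For $F\in P$, let $J(F)$ be the homogeneous ideal whose forms $H$ satisfy $H\lesssim|\nabla F|$ on the unit sphere. Let $h_F(e)$ be the codimension of $J(F)_e$ in $R_e$.

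If $x_iH\in J(F)$ for all $i$, then $H\in J(F)$. A general linear form is therefore a nonzerodivisor modulo $J(F)$. Consequently $h_F$ is nondecreasing, and if $h_F(e-1)=h_F(e)$, then $h_F$ is constant from $e-1$ on.

The first lemma is a form of the generic Thom condition; compare \cite{HMS}.

\begin{lemma}\label{lem:tangent}
Let $s\mapsto F_s\in P$ be a Nash map on a Nash manifold. For $s$ outside a nowhere dense semialgebraic set, the image of its differential at $s$ lies in $J(F_s)$.
\end{lemma}
\begin{proof}
Otherwise the claim fails on an open set for one coordinate derivative $\partial=\partial/\partial s_i$. Choose semialgebraically points $x(s,\varepsilon)$ of the sphere at which
\[
|\nabla F_s|<\varepsilon\,|\partial F_s|.
\]
By Puiseux's theorem with parameters \cite{Paw}, after shrinking the open set, the map $x(s,\tau^q)$ extends analytically across $\tau=0$ for some integer $q\geq 1$.

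The analytic function $\psi(s,\tau)=F_s(x(s,\tau^q))$ is either zero or, after shrinking again, a power of $\tau$ times a unit. In both cases $\partial\psi\lesssim|\psi|$. Euler's identity gives $\psi\lesssim|\nabla F_s|$. Therefore
\[
(\partial F_s)(x)=\partial\psi-\nabla F_s(x)\cdot\partial x\lesssim|\nabla F_s(x)|,
\]
which is a contradiction for small $\tau$.
\end{proof}

\begin{lemma}\label{lem:flow}
If all partial derivatives of $G\in R_{2d}$ lie in $J(F)$, then $G\in I(F)$. In particular, $\codim I(F)\le n\,h_F(2d-1)$.
\end{lemma}
\begin{proof}
By homogeneity, $|\nabla G|\le C|\nabla F|$ on $\R^n$. Follow the flow $\dot x=-\nabla F(x)$ from a point $x_0$. It stays bounded because $x\cdot\nabla F=2dF\ge0$, and it satisfies $\int_0^\infty|\nabla F|^2\,dt\le F(x_0)$. Along some sequence of times $\nabla F\to0$. Then $\nabla G\to0$, and $G\to0$ by Euler's identity. Since $|\frac{d}{dt}G|\le C|\nabla F|^2$, we get $|G(x_0)|\le CF(x_0)$.
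\end{proof}

\begin{prop}\label{prop:upper}
The set of strong extremals has dimension at most $N-\delta$. The set of weak extremals has dimension at most $N-N_d$.
\end{prop}
\begin{proof}
Let $F$ be a general point of a Nash submanifold of $R_{2d}$ of codimension $\kappa$ contained in $P$. By Lemma~\ref{lem:tangent},
\begin{equation}\label{eq:kappa}
h_F(2d)\le\kappa .
\end{equation}
If $F$ is strong, Lemma~\ref{lem:flow} gives $N-1\le n\kappa$.

If $\kappa<N_d$, then $h_F(d)<N_d$, so $J(F)$ contains a form $q\ne0$ of degree $d$. A nonnegative smooth function satisfies $|\nabla F|^2\lesssim F$ on compact sets. Hence $q^2\lesssim F$, and $F$ is not weak.
\end{proof}

We next show that degenerate zeros are incompatible with equality in the first bound.

\begin{prop}\label{prop:round}
A strong extremal $F$ with $h_F(2d)\le\delta$ has exactly $\delta$ zeros, all of them round.
\end{prop}
\begin{proof}
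Lemma~\ref{lem:flow} gives $h_F(2d-1)\ge\delta$. Hence $h_F(e)=\delta$ for all $e\ge2d-1$. Forms in $J(F)$ vanish at the zeros of $F$, so there are finitely many zeros.

At a zero $p$, let $f$ be the dehomogenization of $F$. Let $\mu_p$ and $\iota_p$ be the colengths of the ideals of analytic germs that are $\lesssim|\nabla f|$ and $\lesssim f$, respectively. By \L ojasiewicz's inequalities these colengths are finite, and $|\nabla f|$ is comparable to $|\nabla F|$ near $p$. Interpolation in high degree and the equality $I(F)=\R F$ give
\[
\sum_p\mu_p=\delta,\qquad \sum_p\iota_p\ge N-1 .
\]
At a round zero, $\mu_p=1$ and $\iota_p=n$. We claim that at any other zero
\begin{equation}\label{eq:loss}
\iota_p\le n(\mu_p-1).
\end{equation}
One such zero would give $N-1\le n\delta-n$, which is false. So it suffices to prove \eqref{eq:loss}.

Use the coordinates \eqref{eq:split}, with $c\ge1$. Let $J$, $I$ and $J'$ be the ideals of germs in $x'$ that are $\lesssim|\nabla\varphi|$, $\lesssim\varphi$ and $\lesssim\sqrt\varphi$, respectively. The ideal $J$ has colength $\mu=\mu_p$. It is contained in $(x')^3$, so $\mu\ge c+2$.

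The origin is an isolated critical point and a strict minimum of $\varphi$, so nearby gradient trajectories converge to it. As in Lemma~\ref{lem:flow}, a germ lies in $I$ if it vanishes at $0$ and its $c$ partial derivatives lie in $J$. Thus $I$ has colength at most
\[
1+c\mu\le(c+1)(\mu-1).
\]

Next, $\varphi=O(|x'|^4)$ and its Hessian is $O(|x'|^2)$. Take a step of length $\sqrt\varphi/|x'|$ against the gradient. Taylor's formula and $\varphi\ge0$ give $|\nabla\varphi|\lesssim|x'|\sqrt\varphi$. So $J\subset J'$. Moreover, a socle element $h\notin J$ with $(x')h\subset J$ lies in $J'$. Hence $J'$ has colength at most $\mu-1$.

Every germ in $I+(x'')J'+(x'')^2$ is $\lesssim f$. Therefore
\[
\iota_p\le(c+1)(\mu-1)+(D-c)(\mu-1)=n(\mu-1).\qedhere
\]
\end{proof}

\section{Constructing extremals}\label{sec:construction}

The construction uses the following statement over $\C$, whose proof we postpone to Section~\ref{sec:key}. It concerns every member of the linear system, not only a general one.

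\begin{theorem}\label{thm:key}
Fix $n\ge3$. Let $e$ be sufficiently large, let $N_{e-4}<rn\le N_e$, and let $\Gamma$ be a general $r$-tuple of points of $\C\PP^D$. Then every nonzero form of degree $e$ in $W_\Gamma$ has positive corank at fewer than $r/2$ points of $\Gamma$.
\end{theorem}

For $G\in W_\Gamma$, let $Z_G$ be the scheme supported on $\Gamma$ that is a double point where $G$ has positive corank, and a reduced point elsewhere.

\begin{cor}\label{cor:indep}
Let $d$ be sufficiently large, $rn\le N$, and $\Gamma$ a general $r$-tuple. For every nonzero $G\in W_\Gamma$ of degree $2d$, the scheme $Z_G$ is independent in degree $2d-4$.
\end{cor}
\begin{proof}
If $rn\le N_{2d-4}$, apply Theorem~\ref{thm:AH}. Otherwise $Z_G$ has fewer than $r/2$ double points, so its length is at most
\[
r(n+1)/2\le2N/3\le N_{2d-4}.
\]
Its double points are independent by Theorem~\ref{thm:AH}, and each further general reduced point imposes one more condition. Only finitely many subsets of $\Gamma$ can occur as the set of double points, so one generality assumption covers all $G$.
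\end{proof}

\begin{prop}\label{prop:step}
Let $d$ be sufficiently large and $rn\le N-2$. Suppose that the conclusion of Theorem~\ref{thm:zeros} holds for $r$. Then there is a Nash manifold $\mathcal H\subset P$ of dimension $N-r-1$ whose members have exactly $r+1$ zeros, all round. Moreover, at least one of the following holds:
\begin{enumerate}
\item the map from $\mathcal H$ to $(\R\PP^D)^{r+1}$ given by the zeros is a submersion, and $\dim I(F)=N-(r+1)n$ on $\mathcal H$;
\item all members of $\mathcal H$ are strong extremals.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\Omega_r$ is semialgebraic and that Corollary~\ref{cor:indep} holds throughout $\Omega_r$.

\medskip\noindent
\emph{Step 1: a general boundary point has one new zero, and all its zeros are round.}
For $\Gamma=(p_1,\dots,p_r)\in\Omega_r$, the face $P(\Gamma)$ is a pointed cone of dimension $N-rn\ge2$. The pairs $(F,\Gamma)$ with $F\ne0$ in its relative boundary form a semialgebraic set of dimension
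\[
rD+N-rn-1=N-r-1.
\]
Choose a Nash manifold of this dimension inside that set. Choose on it a point $(F,\Gamma)$ at which the projection to $F$ has locally constant rank and satisfies Lemma~\ref{lem:tangent}.

Let $z_j$ be the local dimension at $p_j$ of the real zero set of $F$. The fiber of the projection has dimension at most $\sum z_j$, so
\begin{equation}\label{eq:hbound}
h_F(2d)\le r+1+\sum_jz_j .
\end{equation}

Consider any zero $q$ of $F$, of corank $c$ and local dimension $z\le c$. In the coordinates \eqref{eq:split}, both $f$ and $\nabla f$ are $O(|x'|^3)$ on the manifold $\{x''=0\}$. So every $H\in J(F)$ vanishes to order three at $q$ along this manifold. This has two consequences.
\begin{itemize}
\item At $q=p_j$ we get at least $1+z_j$ linear conditions on the restriction of $H$ to $Z_F$ at $p_j$.
\item If $c\ge1$, we get at least $z+3$ linear conditions on the restriction of $H$ to $4q$. Indeed, if $z<c$ we have $\binom{c+2}{2}\ge z+3$ conditions. If $z=c$, then $\varphi=0$ and $H$ vanishes on the manifold, which gives $\binom{c+3}{3}\ge z+3$ conditions.
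\end{itemize}

Suppose that $F$ has a zero $q$ that is not round, in $\Gamma$ or not. By Corollary~\ref{cor:indep} and Lemma~\ref{lem:add}, the union of $4q$ with the part of $Z_F$ away from $q$ is independent in degree $2d$. The conditions above then give $h_F(2d)\ge r+2+\sum z_j$, contradicting \eqref{eq:hbound}. Two zeros outside $\Gamma$ lead to the same contradiction.

Since $F$ is not a relative interior point of $P(\Gamma)$, it has exactly one further zero $p_0$, and all its zeros are round.

\medskip\noindent
\emph{Step 2: the manifold $\mathcal H$.}
Fix an affine chart containing $\Gamma^+=(p_0,\dots,p_r)$. For forms near $F$, these points persist as nondegenerate local minima. The differentials of the $r+1$ critical values are the evaluations at the $p_j$, which are independent by Lemma~\ref{lem:add}.

Setting the critical values to zero defines, near $F$, a Nash manifold $\mathcal H$ of dimension $N-r-1$. Its members are nonnegative with exactly $r+1$ zeros, all round, and the last $r$ zeros form a point of $\Omega_r$. Shrinking $\mathcal H$ and changing $F$, we may assume that $\dim W_{\Gamma^+}$ is constant on $\mathcal H$.

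The tangent space of $\mathcal H$ at $F$ is $E=\{H\in R_{2d}: H(p_j)=0\text{ for all }j\}$. Define
\[
\gamma\colon E\to(\R^D)^{r+1},\qquad \gamma(H)=(\nabla H(p_j))_j .
\]
Its kernel is $W_{\Gamma^+}=I(F)$. Let $A$ be the block diagonal matrix of the Hessians of $F$ at the $p_j$; it is positive definite. The derivative of the zeros in the direction $H$ is $-A^{-1}\gamma(H)$. If $\gamma$ is surjective, the first alternative holds. If $W_{\Gamma^+}=\R F$, the second holds.

\medskip\noindent
\emph{Step 3: one of these cases occurs.}
Suppose that $(\im\gamma)^\perp\ne0$ and that there is $G\in W_{\Gamma^+}\setminus\R F$. Let $B$ be the block diagonal matrix of the Hessians of $G$ at the $p_j$.

The spaces $W_{\Gamma^+}$ form a vector bundle over $\mathcal H$. Extend $G$ to a local section, and let $\dot G$ be its derivative in a direction $H\in E$. Differentiating $G(p_j)=0$ and $\nabla G(p_j)=0$ gives
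\[
\dot G\in E,\qquad \gamma(\dot G)=BA^{-1}\gamma(H).
\]
Thus $(\im\gamma)^\perp$ is invariant under $A^{-1}B$. This operator is diagonalizable over $\R$, because $A$ is positive definite. Hence there are $0\ne v\in(\im\gamma)^\perp$ and $s\in\R$ with $(B-sA)v=0$.

The form $G'=G-sF$ is a nonzero member of $W_\Gamma$, and it has positive corank at every $p_j$ with $v_j\ne0$. By Corollary~\ref{cor:indep} and Lemma~\ref{lem:add}, the scheme $Z_{G'}\cup2p_0$ is independent in degree $2d$. So there is $H\in E$ with $\nabla H(p_j)=v_j$ whenever $v_j\ne0$. Then $\gamma(H)\cdot v=|v|^2\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
The case $r=0$ is clear. Suppose that the theorem holds for $r$ and that $(r+1)n\le N-1$. In the notation of the last proof,
\[
\dim W_{\Gamma^+}=N-(r+1)n+\dim(\im\gamma)^\perp .
\]
If $\gamma$ were not surjective, this would be at least $2$, contrary to Step~3. So the first alternative of Proposition~\ref{prop:step} holds, and it gives the theorem for $r+1$.
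\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Apply Proposition~\ref{prop:step} with $r=\delta-1$, which satisfies $rn\le N-2$. In the first alternative $\dim I(F)=N-\delta n\le1$. So in both alternatives $\mathcal H$ consists of strong extremals. It has dimension $N-\delta$, which matches the bound of Proposition~\ref{prop:upper}.

Now stratify the set of strong extremals into Nash manifolds. By \eqref{eq:kappa}, a general point of each stratum of dimension $N-\delta$ satisfies $h_F(2d)\le\delta$. Proposition~\ref{prop:round} shows that it has exactly $\delta$ zeros, all round. Its ray is then exposed, as noted in Section~\ref{sec:prel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
We have $N/N_d\to2^{n-1}>n$, so $N_d<(N-1)/n$ for large $d$. Apply Theorem~\ref{thm:zeros} with $r=N_d$. A general $\Gamma\in\Omega_r$ lies on no hypersurface of degree $d$, so every nonzero form in $P(\Gamma)$ is a weak extremal.

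The relative interior points of $P(\Gamma)$ have zero set exactly $\Gamma$. As $\Gamma$ varies, they therefore fill a set of dimension $rD+N-rn=N-N_d$. Proposition~\ref{prop:upper} gives the reverse inequality.
\end{proof}

\section{Hypersurfaces singular at general points}\label{sec:key}

We now prove Theorem~\ref{thm:key}. We work over $\C$, with polynomials of degree at most $e$ on $\C^D$. Implied constants, and the positive constants $c_0,c_1$, depend only on $n$. Put
\[
k=N_e-rn,\qquad w=N_e-N_{e-3}.
\]
Both numbers are $O(e^{D-1})$, while $r\ge c_0e^D$.

The plan is as follows. A counterexample must be singular along a variety $Y$ through many of the points. The first derivatives of the counterexample with respect to the points then give an upper bound for a certain space of functions on $Y$. Its second derivatives give a larger lower bound.

We assume that $\Gamma=(p_1,\dots,p_r)$ is general in the following finitely many respects.
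\begin{enumerate}
\item[(G1)] The double points at $\Gamma$ are independent in degree $e$, so $\dim W_\Gamma=k$.
\item[(G2)] For each $m$, no $N_m$ of the points lie on a hypersurface of degree $m$.
\item[(G3)] Each subset of $\Gamma$, taken as reduced points, imposes as many conditions as possible on the polynomials of degree at most $e-1$ that are singular at the remaining points.
\item[(G4)] If $t$ of the points lie on an irreducible curve of degree $b\le e^{D-1}$ and geometric genus $g$, then $t(D-1)\le4g+n(b+1)$.
\end{enumerate}
Condition (G4) holds for general $\Gamma$ by a parameter count. Such a curve is given by its normalization (at most $3g$ parameters), a line bundle of degree $b$ ($g$ parameters), and $n$ sections (at most $n(b+1)$ parameters).

Suppose that the theorem fails. The set of $\Gamma$ for which it fails is then constructible and dense. So on some Euclidean open set there is a holomorphic branch $\Gamma\mapsto G_\Gamma\in W_\Gamma\setminus\{0\}$ of an algebraic function, such that $G_\Gamma$ has positive corank at $r/2$ or more of the points.

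Let $c_j$ be the corank of $G_\Gamma$ at $p_j$, and let $z_j\le c_j$ be the local dimension there of $\Sing G_\Gamma=\{G_\Gamma=0,\ \nabla G_\Gamma=0\}$. After shrinking the open set, these numbers and the rank of $\Gamma\mapsto G_\Gamma$ are constant. Fix one $\Gamma$ in the open set and write $G=G_\Gamma$.

\subsection{A large component of the singular locus}

\begin{lemma}\label{lem:component}
There are an irreducible component $Y$ of $\Sing G$, of dimension $z\ge1$ and degree at most $e^{D-z}$, and a set $S$ of $t\ge c_1e^D$ indices with the following property. For $j\in S$, the point $p_j$ is a smooth point of $Y$, and $c_j=z_j=z$.
\end{lemma}
\begin{proof}
Let $Q_j$ be the Hessian of $G$ at $p_j$. The derivative $\dot G$ of $G_\Gamma$ in a direction $(\dot p_j)_j$ satisfies
\begin{equation}\label{eq:Gdot}
\dot G(p_j)=0,\qquad \nabla\dot G(p_j)=-Q_j\dot p_j .
\end{equation}
By (G1), it lies in a space of dimension $k+\sum(D-c_j)$. So the fibers of $\Gamma\mapsto G_\Gamma$ have dimension at least $\sum c_j-k$. The fiber through $\Gamma$ lies in $(\Sing G)^r$, hence $\sum(c_j-z_j)\le k$.

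For large $e$, it follows that at least $r/4$ indices satisfy $c_j=z_j\ge1$. At least $r/(4D)$ of them share a common value $z$, and $z\le D-1$ because $G\neq0$. At these points the scheme $\Sing G$ is smooth, since its tangent space is $\ker Q_j$.

Let $Y_\alpha$ be the $z$-dimensional components of $\Sing G$, and let $t_\alpha$ be the number of these points on $Y_\alpha$. The refined B\'ezout theorem \cite[Section 12.3]{Ful} gives $\sum\deg Y_\alpha\le e^{D-z}$.

The Hilbert function of $Y_\alpha$ in degree $m$ is at most $\deg Y_\alpha\cdot\binom{m+z}{z}$ \cite{Cha}. So $Y_\alpha$ lies on a hypersurface of degree $O((\deg Y_\alpha)^{1/(D-z)})$. By (G2), we get $t_\alpha^{(D-z)/D}=O(\deg Y_\alpha)$. With $t=\max t_\alpha$, we conclude that
\[
\frac{r}{4D}\le\sum_\alpha t_\alpha\le t^{z/D}\sum_\alpha t_\alpha^{(D-z)/D}=O(t^{z/D}e^{D-z}).
\]
Hence $t\ge c_1e^D$.
\end{proof}

\subsection{Second derivatives}

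Put $\rho=D-z$ and $K=\C(Y)$. Choose general linear coordinates $(x',x'')\in\C^z\times\C^\rho$. Then the $\rho\times\rho$ Hessian $G''$ of $G$ in the variables $x''$ is invertible at $p_j$ for all $j\in S$. It defines a nondegenerate symmetric pairing
\[
\langle a,b\rangle=a^T(G''|_Y)^{-1}b
\]
on $K^\rho$, which is regular at these points. For a polynomial $H$, let $\sigma(H)\in K^\rho$ be the restriction to $Y$ of its gradient in $x''$.

We introduce the following spaces.
\begin{itemize}
\item $V_m$ consists of the polynomials of degree at most $m$ that are singular at $p_j$ for all $j\notin S$.
\item $U_m\subset K$ is the image of $V_m$ under restriction to $Y$, and $T_m$ is the kernel of this restriction.
\item $M_m=\sigma(T_m)\subset K^\rho$. We abbreviate $U=U_e$ and $M=M_e$.
\item $T^0\subset V_e$ consists of the derivatives of $G_\Gamma$ in directions that move only the points indexed by $S$, and $M^0=\sigma(T^0)$.
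\end{itemize}

\begin{lemma}\label{lem:pairing}
The following statements hold.
\begin{enumerate}
\item[(a)] $M^0\subset M$ and $\langle M^0,M^0\rangle\subset U$.
\item[(b)] Evaluation at the points $p_j$, $j\in S$, maps $M^0$ onto $(\C^\rho)^t$.
\item[(c)] $\dim U\le(z+1)t+k$ and $\dim M/M^0\le k$.
\item[(d)] For $a\le3$, the subspaces $U_{e-a}\subset U$ and $M_{e-a}\subset M$ have codimension at most $w$. Their products with polynomials of degree at most $a$ lie in $U$ and $M$, respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $j\in S$. For configurations near $\Gamma$, solve the equations $\partial G_\Gamma/\partial x''=0$ near $p_j$ in the form $x''=\psi(x',\Gamma)$. This graph is a connected $z$-dimensional manifold. It contains the local singular locus of $G_\Gamma$, which also has dimension $z$. Therefore $G_\Gamma(x',\psi(x',\Gamma))=0$ identically.

Let $s,s'$ be coordinates of points indexed by $S$. Differentiating this identity once and twice gives
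\[
\partial_sG=0,\qquad
\partial_s\partial_{s'}G=\langle\sigma(\partial_sG),\sigma(\partial_{s'}G)\rangle
\]
on an open piece of $Y$, hence on all of $Y$. While only these points move, $G_\Gamma$ stays in the linear space $V_e$, and so do its derivatives. This proves (a), and also $T^0\subset T_e$.

Part (b) follows from \eqref{eq:Gdot} and the invertibility of $G''(p_j)$.

By (G1), we have $\dim V_e=k+t(z+1+\rho)$, and $U$ surjects onto the $1$-jets along $Y$ at the $t$ points. Hence $\dim T_e\le k+t\rho$. By (b), $\dim T^0\ge t\rho$. These two inequalities give (c).

For (d), note that $V_{e-a}\subset V_e$ and $T_{e-a}\subset T_e$ have codimension at most $w$, and that $\sigma(qH)=q\,\sigma(H)$ when $H$ vanishes on $Y$.
\end{proof}

It remains to contradict the bound on $\dim U$ in (c).

\subsection{The case $z\ge2$}\label{sec:high}

Let $y_1,y_2,\dots$ be general points of $Y$. Let $M[j]\subset M$ consist of the elements that vanish to order at least two at $y_1,\dots,y_j$. Let $U[j]\subset U$ consist of the functions that vanish to order at least four at these points.

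If $\dim U[j]>w$, then $U[j]$ contains a nonzero element of $U_{e-3}$. Its products with polynomials of degree at most three lie in $U[j]$ and realize all $3$-jets at the general point $y_{j+1}$. By induction,
\begin{equation}\label{eq:Ubig}
\dim U[j]>w\quad\Longrightarrow\quad\dim U\ge j\binom{z+3}{3}.
\end{equation}

Let $L_j\subset K^\rho$ be the $K$-span of $M[j]$, and let $\rho_j$ be its dimension over $K$. The sequence $\rho_j$ is nonincreasing. For every $K$-linear functional $\lambda$ that is nonzero on $L_j$, we have
\begin{equation}\label{eq:plateau}
\rho_j=\rho_{j+i}\quad\Longrightarrow\quad\dim_\C\lambda(M[j])>i .
\end{equation}
Indeed, each of the next $i$ general points makes the image under $\lambda$ strictly smaller, and the last image is still nonzero. In particular, if $\rho_j=\rho_{j+i}$, then every subspace of $M[j]$ of codimension at most $i$ spans $L_j$ over $K$.

\begin{lemma}\label{lem:fullrank}
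We have $\rho_j=\rho$ for all $j<t/(z+1)-\rho w$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:late}
\rho_j=\rho_{j+w}<\rho\quad\Longrightarrow\quad j\ge t/(z+1).
\end{equation}
Under this hypothesis, adding a general point does not change $L_j$. Exchanging the points one at a time, we see that $L=L_j$ does not depend on the general points $y_1,\dots,y_j$.

By \eqref{eq:plateau} and Lemma~\ref{lem:pairing}(d), the space $M_{e-1}\cap M[j]$ spans $L$. So for each $i\le j$, the larger space $M_{e-1}\cap L\cap M[i-1]$ spans $L$, and hence spans the fiber of $L$ at the general point $y_i$. Multiplying by polynomials of degree at most one, we find that $L\cap M[i-1]$ realizes all $1$-jets of sections of $L$ at $y_i$. Therefore $M\cap L$ realizes arbitrary $1$-jets of sections of $L$ at $y_1,\dots,y_j$ simultaneously.

Let $\overline M$ be the image of $M$ in $K^\rho/L$. Suppose that the image of $a\in M$ vanishes to order two at $y_1,\dots,y_j$. Subtracting an element of $M\cap L$ moves $a$ into $M[j]\subset L$, so the image of $a$ is zero. Thus
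\[
\dim\overline M\le j(z+1)(\rho-\rho_j).
\]
On the other hand, at each of the $t$ points indexed by $S$, the values of elements of $M\cap L$ span a space of dimension at most $\rho_j$. Lemma~\ref{lem:pairing}(b) then gives $\dim\overline M\ge t(\rho-\rho_j)$. This proves \eqref{eq:late}.

Now suppose that $\rho_j<\rho$ for some $j<t/(z+1)-\rho w$. The $\rho+1$ numbers $\rho_j,\rho_{j+w},\dots,\rho_{j+\rho w}$ are nonincreasing and lie in $\{0,\dots,\rho-1\}$. So two consecutive ones are equal, contradicting \eqref{eq:late}.
\end{proof}

Put
\[
\theta=\left\lceil\frac{t}{z+1}\right\rceil-\rho w-1-(w+k)=\frac{t}{z+1}-O(e^{D-1}).
\]
By Lemma~\ref{lem:fullrank}, $\rho_\theta=\rho_{\theta+w+k}=\rho$. By \eqref{eq:plateau} and Lemma~\ref{lem:pairing}(c), every nonzero functional $\lambda$ on $K^\rho$ satisfies
\[
\dim\lambda(M^0\cap M[\theta])>w.
\]
In particular there is a nonzero $a\in M^0\cap M[\theta]$. Take $\lambda=\langle a,\cdot\,\rangle$. By Lemma~\ref{lem:pairing}(a), this functional maps $M^0\cap M[\theta]$ into $U[\theta]$. Now \eqref{eq:Ubig} gives
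\[
\dim U\ge\frac{(z+2)(z+3)}{6}\,t-O(e^{D-1})\ge\Big(z+1+\frac13\Big)t-O(e^{D-1}).
\]
Since $t\ge c_1e^D$, this contradicts Lemma~\ref{lem:pairing}(c) for large $e$.

\subsection{The case $z=1$}

Now $Y$ is a curve and $\dim U\le2t+k$. We first extract a scalar linear series from $M^0$.

Fix $j_0\in S$. By Lemma~\ref{lem:pairing}(b), there are $a_1,\dots,a_\rho\in M^0$ that are orthonormal at $p_{j_0}$ and vanish at the other $t-1$ points indexed by $S$. They form a $K$-basis of $K^\rho$. Let $U'\subset U$ be the subspace vanishing at those $t-1$ points, so that $\dim U'\le t+k+1$. The map $a\mapsto(\langle a,a_i\rangle)_i$ embeds $M^0$ in $(U')^\rho$.

Let $B\subset U'$ consist of the functions $f$ for which $(f,0,\dots,0)$ lies in the image. Then
\[
\beta:=\dim B\ge\rho t-(\rho-1)(t+k+1)\ge t-O(e^{D-1}).
\]
If $a^*$ is the first vector of the basis dual to $(a_i)$, then $Ba^*\subset M^0$. The function $u=\langle a^*,a^*\rangle$ is nonzero, since it equals $1$ at $p_{j_0}$. Writing $B^2$ for the span of products of two elements of $B$, we obtain
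\begin{equation}\label{eq:B2}
uB^2\subset U .
\end{equation}
Since $\dim B^2\ge2\beta-1$, this subspace has codimension $O(e^{D-1})$ in $U$.

Next, the map defined by $B$ is birational onto its image. We have $\dim V_{e-1}\ge tn-w\ge t$, so (G3) gives $\dim U_{e-1}\ge t$. For a coordinate function $x_i$, the conditions $f\in uB^2$ and $x_if\in uB^2$ have codimension $O(e^{D-1})$ on $f\in U_{e-1}$. Some $f\ne0$ therefore satisfies both. Hence $x_i$ lies in the field generated by the ratios of elements of $B$, and that field is $K$.

Let $g$ be the geometric genus of $Y$, and let $b$ be the degree of its image in $\PP^{\beta-1}$. We use two classical estimates \cite[Chapter III]{ACGH}. Castelnuovo's argument with a general hyperplane section gives
\[
\dim B^2\ge\beta+\min(b,\,2\beta-3).
\]
The theorems of Riemann--Roch and Clifford give $b\ge\beta-1+\min(g,\beta-1)$. Together they yield
\[
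\dim B^2\ge2\beta-1+\min(g,\,\beta-2).
\]
Finally, $\deg Y\le e^{D-1}$ and $D\ge2$, so (G4) gives $g\ge t/4-O(e^{D-1})$. By \eqref{eq:B2},
\[
2t+k\ge\dim U\ge\tfrac94\,t-O(e^{D-1}),
\]
which is false for large $e$. This completes the proof of Theorem~\ref{thm:key}.\qed

\section{Ternary forms and the moment cone}\label{sec:cons}

For plane curves, the theory of Severi varieties can replace Section~\ref{sec:construction} and gives the exact range of degrees.

\begin{prop}\label{prop:ternary}
For $n=3$, Theorem~\ref{thm:strong} holds for every $d\ge4$.
\end{prop}
\begin{proof}
The results of Section~\ref{sec:upper} hold in every degree, so we only need a family of strong extremals of dimension $N-\delta$. Here $\delta=\lceil d(2d+3)/3\rceil$, and $\delta<d^2$ for $d\ge4$.

The variety $\mathcal V$ of irreducible plane curves of degree $2d$ with exactly $\delta$ nodes and no other singularities is irreducible of codimension $\delta$ \cite{Har}. By Treger's theorem \cite{Tre}, a general member of $\mathcal V$ is determined by its nodes whenever $d(2d+3)/3\le\delta\le(2d-1)(d-1)$ and $(2d,\delta)\ne(6,9)$. For such a member $F$ with nodes $\Gamma$ we have $\dim W_\Gamma=1$, since nearby members of $W_\Gamma$ also lie in $\mathcal V$ and have the same nodes.

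Choose real forms $g_1,g_2$ of degree $d$ that meet transversally in $d^2$ real points, such that the curve $g_1+ig_2=0$ is smooth. The singular points of $g_1^2+g_2^2$ are exactly its $d^2$ round zeros, and they are independent in degree $2d$. Perturb this form so that $\delta$ of the critical values remain zero and the others become positive.

This gives a real manifold of dimension $N-\delta$ of nonnegative forms with $\delta$ round zeros and no other complex singularities. They are irreducible, because at least one node joining the two components has been smoothed. The manifold is thus Zariski dense in the cone over $\mathcal V$, so its general member satisfies $I(F)=W_\Gamma=\R F$.
\end{proof}

The dual cone $P_{n,2d}^*$ is the cone of degree $2d$ moments of measures on the sphere. Equivalently, it is the cone of sums of $2d$-th powers of real linear forms. Theorem~\ref{thm:zeros} shows that its boundary meets every proper secant variety of the Veronese variety in a Zariski dense set.

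\begin{cor}\label{cor:moment}
Let $n\ge3$, let $d$ be sufficiently large, and let $1\le r\le(N-1)/n$. The boundary of $P_{n,2d}^*$ contains an $rn$-dimensional set of functionals that have a unique representing measure on $\R\PP^{n-1}$, with exactly $r$ atoms. This set is Zariski dense in the cone over the $r$-th secant variety of the Veronese variety. In particular, if $n$ divides $N-1$, the secant hypersurface is a component of the algebraic boundary of $P_{n,2d}^*$.
\end{cor}
\begin{proof}
For $\Gamma\in\Omega_r$ and weights $w_j>0$, put $\lambda=\sum w_j\,\mathrm{ev}_{p_j}$, with evaluations taken at unit vectors. The functional $\lambda$ annihilates a form $F\in P$ with zero set $\Gamma$. So it lies on the boundary, and every representing measure is supported on $\Gamma$. The weights are determined because the evaluations are independent.

The differential of $(\Gamma,w)\mapsto\lambda$ has image $W_\Gamma^\perp$, which has dimension $rn$. The cone over the secant variety is irreducible of dimension at most $rn$, so these functionals are Zariski dense in it.
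\end{proof}

\end{document}
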